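# Continuous spins near the percolation threshold in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spin $O(N)$ model, $N\ge2$, on the clusters of site percolation on the triangular lattice. Let $\zeta$ be the resistance exponent of critical percolation. At $p=\frac12$ we prove that the thermal correlation length is $\beta^{1/\zeta+o(1)}$ and that the susceptibility is $\beta^{43/(24\zeta)+o(1)}$. For the XY model we prove that the Berezinskii–Kosterlitz–Thouless temperature vanishes as $(p-\frac12)^{4\zeta/3+o(1)}$. This establishes, in the plane, Coniglio's 1981 prediction that the crossover exponent of a dilute magnet with continuous symmetry is determined by electrical resistance. The first half of the proof gives estimates for spins on an arbitrary finite graph in terms of its resistance diameter. The second half supplies the resistance bounds, at and slightly above the threshold.

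## 1 Introduction and main results

### 1.1 Introduction

A ferromagnet with randomly deleted sites can order only if the remaining sites percolate. Its phase boundary therefore ends at zero temperature and density $p_c$, and the shape of the boundary near this point defines the *crossover exponent* $\phi$. For the Ising model $e^{-2\beta_c(p)}$ is comparable to $p-p_c$, so $\phi=1$ [ACCN87].

Coniglio [Con81] predicted that continuous spins behave differently, because a twist can be spread over a whole cluster at a cost given by its conductance. Suppose that a critical cluster of diameter $n$ has resistance about $n^\zeta$, and let $\nu$ be the percolation correlation length exponent. The prediction is that the thermal correlation length at $p_c$ grows like $\beta^{1/\zeta}$, and that $\phi=\nu\zeta$. The question arose from neutron scattering on two-dimensional dilute magnets [BCSTG80]. It was later studied by an expansion around six dimensions [HL87, HA89].

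Rigorous results for continuous spins are recent. Dario and Garban [DG25] proved that the XY model has a Berezinskii–Kosterlitz–Thouless (BKT) phase on every supercritical cluster of $\mathbb Z^2$. Dario, van Engelenburg and Garban [DEG26] did the same for the Villain model, and Pei [Pei26] showed that the XY phase boundary is locally Lipschitz for $p>p_c$. These results do not identify the behaviour as $p\downarrow p_c$. On the percolation side, Đanković, Markering, Miller and Yuan [DMMY26] proved that $\zeta$ exists for the triangular lattice.

We prove both parts of Coniglio's prediction on the triangular lattice: the first for every $N\ge2$, and the second for the XY model. One inequality in each part is a spin-wave bound. The opposite inequality is harder, since a critical cluster has cycles on all scales and vortices can form around any of them.

Our estimates lose factors of size $n^{o(1)}$. We leave open whether the BKT temperature is comparable, up to constants, to the conductance of a box at the percolation correlation length.

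### 1.2 Spins on a finite graph

Let $\Gamma$ be a finite graph with couplings $J_e\ge0$. The $O(N)$ model assigns unit vectors $S_x\in\mathbb R^N$ to the vertices, with density proportional to $\exp\sum_{e=\{x,y\}}J_e\,S_x\cdot S_y$. We write $P$ for this measure and $\langle\cdot\rangle$ for its expectation. The XY model is the case $N=2$, and there we write $S_x=e^{i\theta_x}$.

The *Villain model* with resistances $\tau_e>0$ has density proportional to $\prod_e v_{\tau_e}(\nabla_e\theta)$, where
$$v_\tau(\theta)=\sum_{k\in\mathbb Z}e^{-\tau k^2/2}e^{ik\theta}=\sqrt{2\pi/\tau}\sum_{l\in\mathbb Z}e^{-(\theta+2\pi l)^2/2\tau}.$$
If every $\tau_e$ equals $1/K$, we say that it has inverse temperature $K$.

Let $\mathcal E(f;A)$ be the sum of $(\nabla_ef)^2$ over the edges within $A$. Let $R(\cdot,\cdot)$ denote effective resistance when every edge is a unit resistor; see [LP16]. For a connected graph $H$ put
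$$\rho(H)=1\vee\max_{x,y\in H}R_H(x,y),\qquad \operatorname{osc}(H)=\max_{x,y\in H}|S_x-S_y|.$$
The resistance in $\rho(H)$ is measured in $H$ itself.

**Theorem 1.1.** *Let $H$ be a connected subgraph of $\Gamma$ with $m\ge1$ edges, on which $J_e\ge\beta$, and let $0<t\le1$. There are constants $c,C$, depending only on $N$, such that the following hold.*

*(a) If $N=2$, or if $H$ is a single edge, then $P(\operatorname{osc}(H)>t)\le Cm\,e^{-c\beta t^2/\rho(H)}$.*

*(b) For every $N\ge2$, $P(t<\operatorname{osc}(H)\le\frac14)\le Cm\,e^{-c\beta t^2/\rho(H)}$.*

No assumption is made on $\Gamma$ outside $H$. A different lower bound on XY correlations in terms of resistance appears in [DM26].

The second theorem allows a network of small resistance diameter to be replaced by one edge.

**Theorem 1.2.** *For each $K>0$ there is $C_K<\infty$ with the following property. Let $\Gamma$ be obtained from a finite graph $\Gamma_0$ by replacing each edge $\{x,x'\}$ with a connected graph containing $x$ and $x'$, these graphs being otherwise disjoint. Suppose that each such graph $H$ has at most $m$ edges and $\rho(H)\le\rho$. If all couplings equal $\beta\ge C_K\,\rho\log(2m)$, then for $x,y\in\Gamma_0$,*
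$$\langle\cos(\theta_x-\theta_y)\rangle^{\rm XY}_\Gamma\ \ge\ \mathbb E\,\langle\cos(\theta_x-\theta_y)\rangle^{\rm Vil}_{\Gamma_0'} .$$
*Here the Villain model has inverse temperature $K$, and $\Gamma_0'$ keeps each edge of $\Gamma_0$ independently with probability $\frac34$.*

### 1.3 The dilute model

We represent the triangular lattice as $\mathbb Z^2$, with neighbours differing by $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,-1)$. Distances and diameters refer to the maximum norm $|\cdot|$. Let
$$B(x,r)=\{y:|y-x|\le r\},\qquad\partial B(x,r)=\{y:|y-x|=r\},\qquad B(r)=B(0,r).$$

Give the sites independent uniform labels $U_x\in[0,1]$, with law $\mathbb P$. A site is *$p$-open* if $U_x\le p$, and $\omega_p$ is the graph induced by the $p$-open sites. Resistance in $\omega_p$ is written $R_p$. The threshold is $p_c=\frac12$, and "open" means $\frac12$-open.

Let $\zeta$ be the exponent called $\beta^{\rm res}$ in [DMMY26]. It is characterised by (P1) in Section 3.1, and it lies in $[\frac34,\frac43]$ [MY25, DMMY26].

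Put the coupling $\beta$ on each edge of $\omega_p$ and set
$$g_{p,\beta}(x)=\mathbb E\big[\langle S_0\cdot S_x\rangle\,1_{\{0\leftrightarrow x\}}\big].$$
At $p=\frac12$ all clusters are finite, so this is well defined. For $p>\frac12$ we take $N=2$ and use the increasing limit of finite boxes with free boundary conditions.

**Theorem 1.3.** *Let $N\ge2$ and $k\ge0$. As $\beta\to\infty$,*
$$\sum_x|x|^k\,g_{1/2,\beta}(x)=\beta^{(43/24+k)/\zeta+o(1)}.$$
*In particular, the susceptibility is $\beta^{43/(24\zeta)+o(1)}$, and the correlation length of each order $k>0$ is $\beta^{1/\zeta+o(1)}$.*

**Theorem 1.4.** *Let $N=2$ and $\phi=\frac43\zeta$. For each $\delta>0$, the following hold for all $p>\frac12$ sufficiently close to $\frac12$, with constants depending on $p$.*

*(a) If $\beta\le(p-\frac12)^{-\phi+\delta}$, then $g_{p,\beta}(x)\le Ce^{-c|x|}$.*

*(b) If $\beta\ge(p-\frac12)^{-\phi-\delta}$, then $g_{p,\beta}(x)\ge c/(1+|x|)$.*

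*Hence the BKT temperature is $(p-\frac12)^{\phi+o(1)}$, whether it is defined by the loss of exponential decay or by the onset of a polynomial lower bound.*

**Remark.** The value of $\zeta$ is not known. The numerical estimate $\zeta=0.9826(8)$ of [Gra99] gives $1/\zeta\approx1.018$ and $\phi\approx1.310$.

Section 2 proves Theorems 1.1 and 1.2. Section 3 states three propositions about percolation and deduces Theorems 1.3 and 1.4 from them. The propositions are proved in Sections 4 and 5. The letters $c,C$ stand for positive finite constants which may differ at each appearance.

## 2 Spins on a fixed graph

### 2.1 Correlation inequalities

We use three classical facts about the XY model.

- *Ginibre's inequality* [Gin70]. The correlation $\langle S_x\cdot S_y\rangle$ is nonnegative and nondecreasing in each $J_e$. Identifying two vertices amounts to joining them by an infinite coupling, so it also increases correlations.
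- *The Lieb–Rivasseau inequality* [Lie80, Riv80]. Suppose that $\Gamma$ is the edge-disjoint union of $\Gamma_1\ni y$ and $\Gamma_2\ni x$, whose common vertices lie in $D$. Then $\langle S_y\cdot S_x\rangle_\Gamma\le\sum_{z\in D}\langle S_y\cdot S_z\rangle_{\Gamma_1}\langle S_z\cdot S_x\rangle_\Gamma$.
- *The McBryan–Spencer bound* [MS77]. For every real function $f$,
$$\langle S_x\cdot S_y\rangle\le\exp\Big(f(y)-f(x)+\sum_eJ_e(\cosh\nabla_ef-1)\Big).$$

For general $N$, let $\sigma_x=|\sigma_x|e^{i\theta_x}$ be the projection of $S_x$ on the first two coordinates. Given the other coordinates of all the spins, $\theta$ is an XY model with couplings $J_{xy}|\sigma_x||\sigma_y|$. Also $\langle S_x\cdot S_y\rangle=\frac N2\langle\sigma_x\cdot\sigma_y\rangle$, which is therefore nonnegative.

**Lemma 2.1.** *Suppose that $J_e\le\beta$ for all $e$, with $\beta\ge1$. If $x\notin A$ and $y\in A$, then $\langle S_x\cdot S_y\rangle\le\frac N2e^{-R(x,A)/4\beta}$.*

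*Proof.* By the conditioning just described, it suffices to treat $N=2$. We may assume $R(x,A)<\infty$. Let $u$ be the voltage of the unit current from $x$ to $A$, with $u=0$ on $A$. Then $|\nabla u|\le1$, and both $u(x)$ and the energy of $u$ equal $R(x,A)$. Take $f=u/2\beta$ in the McBryan–Spencer bound, and use $\cosh s-1\le s^2$ for $|s|\le1$. ∎

Now orient the edges. For $d\in\mathbb Z^\Gamma$ and even, nonnegative, summable weights $W_e$ on $\mathbb Z$ with $W_e(0)>0$, let
$$Z_W(d)=\sum_{k:\ \operatorname{div}k=d}\ \prod_eW_e(k_e),$$
where the sum is over integer flows. If $W_e(k)=e^{-\tau_ek^2/2}$, then Fourier expansion shows that $Z_W(0)$ is the Villain partition function $Z(\tau)$, and that $\langle\cos(d\cdot\theta)\rangle=Z_W(d)/Z_W(0)$.

The next lemma is Ginibre's duplication argument written in Fourier variables; compare [RS17].

**Lemma 2.2.** *Given two families of weights $W,V$, let $M_e(a,b)=W_e(\frac{a+b}2)V_e(\frac{a-b}2)$ for integers $a,b$ of equal parity, and let $M_e(a,b)=0$ otherwise. If every kernel $M_e$ is positive semidefinite, then*
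$$Z_W(d)/Z_W(0)\ge Z_V(d)/Z_V(0).$$

*Proof.* Let $Q$ be the positive semidefinite bilinear form with kernel $\prod_eM_e(a_e,b_e)$. Let $F_\pm$ be the indicator of the integer flows with divergence $\pm d$. Substituting $a=k+l$ and $b=k-l$ gives
$$Q(F_+,F_+)=Q(F_-,F_-)=Z_W(d)Z_V(0),\qquad Q(F_+,F_-)=Z_W(0)Z_V(d).$$
Now apply the Cauchy–Schwarz inequality. The sums converge absolutely, so it extends from finitely supported functions to $F_\pm$. ∎

If $W(k)=e^{-\tau k^2/2}h(k)$ and $V(k)=e^{-\tau'k^2/2}$, then on each parity class
$$M(a,b)=e^{-\tau(a^2+b^2)/4}\;e^{-(\tau'-\tau)(a-b)^2/8}\;h\big(\tfrac{a+b}2\big).\tag{2.1}$$
For $h=1$ and $\tau'\ge\tau$ this kernel is positive semidefinite. We recover the known fact that Villain correlations are nonincreasing in each $\tau_e$. In particular, they decrease when an edge is deleted.

The XY model is a mixture of Villain models. This representation comes from [HW74], and is used in [AHPS21, DEG26].

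**Lemma 2.3.** *For $J>0$ there is a probability measure $\nu_J$ on $(0,\infty)$ such that $e^{J\cos\theta}$ is proportional to $\int v_\tau(\theta)\,\nu_J(d\tau)$, and $\nu_J(\tau>4/J)\le Ce^{-cJ}$.*

*Proof.* Start a planar Brownian motion $X$ at $\sqrt J$, and condition on $|X_1|=\sqrt J$. The argument $\theta$ of $X_1$ then has density proportional to $e^{J\cos\theta}$. By the skew-product decomposition, the winding of $X$ given $|X|$ is a centred Gaussian with variance $\tau=\int_0^1|X_s|^{-2}ds$. Let $\nu_J$ be the law of $\tau$.

If $\tau>4/J$, then $\min|X|<\sqrt J/2$. The event $|\theta|>1$ has probability at most $Ce^{-cJ}$. Given $\theta\in[-1,1]$, the path $X$ is a Brownian bridge whose mean has modulus at least $\sqrt J\cos\frac12>0.8\sqrt J$. It therefore reaches modulus $\sqrt J/2$ with probability at most $Ce^{-cJ}$. ∎

Thus the XY measure is obtained by sampling $\tau$ with law proportional to $Z(\tau)\prod_e\nu_{J_e}(d\tau_e)$, and then sampling a Villain model with resistances $\tau$. The function $Z(\tau)$ is nonincreasing. Two applications of the Harris inequality therefore give
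$$P(\tau_e>4/J_e)\le Ce^{-cJ_e},\tag{2.2}$$
$$\langle\cos(\theta_x-\theta_y)\rangle^{\rm XY}\ge\int\langle\cos(\theta_x-\theta_y)\rangle^{\rm Vil}_\tau\prod_e\nu_{J_e}(d\tau_e).\tag{2.3}$$

### 2.2 Counting vortices

Let $H$ be a connected graph with $m$ edges and resistances $\tau_e\le\tau_*$, and put $\kappa=\tau_*\rho(H)$. Then $\kappa$ bounds each $\tau_e$, and it bounds each effective resistance in the network $(H,\tau)$.

Give the antisymmetric functions on oriented edges the inner product $(\eta,\eta')=\sum_e\eta_e\eta'_e/\tau_e$. Let $\Lambda$ consist of those $\psi$ which are orthogonal to all gradients and whose sum around every cycle lies in $2\pi\mathbb Z$. An element of $\Lambda$ is determined by these sums. We think of it as a configuration of vortices.

**Lemma 2.4.** *There are absolute constants $c,C$ such that, if $q=Cme^{-c/\kappa}<1$, then*
$$\sum_{\psi\in\Lambda}e^{-\|\psi\|^2/2}\le(1-q)^{-1}.$$

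The proof finds disjoint events for a Gaussian field. Similar counting is used in the dual Sudakov inequality and, for cutsets, in [EST25].

*Proof.* Replace each edge $e$ by a segment of length $\tau_e$, and fix a vertex $o$. Let the real and imaginary parts of $\Phi$ be independent Gaussian free fields on this metric graph, pinned to zero at $o$. At vertices they have variance at most $\kappa$, and along edges they are interpolated by Brownian bridges of duration at most $\kappa$. A union bound shows that $\sup|\Phi|<1$ with probability at least $1-q$.

For $\psi\in\Lambda$, spread $\psi_e$ uniformly along $e$ and put $f_\psi(x)=\exp(i\int_o^x\psi)$. This is a well-defined map to the unit circle, with Dirichlet energy $\|\psi\|^2$. Let
$$A_\psi=\{\sup|1+\Phi-f_\psi|<1\}.$$
On $A_\psi$ the map $1+\Phi$ is homotopic to $f_\psi$ in $\mathbb C\setminus\{0\}$, so its winding numbers determine $\psi$. Hence the events $A_\psi$ are disjoint.

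The set $\{\sup|\Phi|<1\}$ is symmetric. By the Cameron–Martin formula and Jensen's inequality, $A_\psi$ therefore has probability at least $(1-q)e^{-\|\psi\|^2/2}$. Summing over $\psi$ completes the proof. ∎

We enlarge the Villain measure by integers $l_e$, so that $\eta_e=\nabla_e\theta+2\pi l_e$ carries the weight $\prod_ee^{-\eta_e^2/2\tau_e}$. On $H$, the orthogonal decomposition of $\eta$ takes the form
$$\eta=\nabla u+\psi,\qquad\psi\in\Lambda.\tag{2.4}$$

### 2.3 Proofs of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.* Suppose first that $N=2$. By (2.2), apart from an event of probability at most $Cme^{-c\beta}$, we have $\tau_e\le4/\beta$ on $H$. Fix such a $\tau$, and take $\kappa=4\rho(H)/\beta$. We may assume that $q\le\frac12$ in Lemma 2.4, since otherwise the required bound is trivial.

For any real $j=(j_e)$, completing the square gives
$$\big\langle e^{\sum_e j_e\eta_e}\big\rangle=e^{\sum_e\tau_ej_e^2/2}\,\frac{\int\prod_ev_{\tau_e}(\nabla_e\theta-\tau_ej_e)\,d\theta}{\int\prod_ev_{\tau_e}(\nabla_e\theta)\,d\theta}\le e^{\sum_e\tau_ej_e^2/2}.\tag{2.5}$$
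The ratio is at most one because $v_\tau$ has nonnegative Fourier coefficients. This form of Gaussian domination is familiar from [MMP78].

Let $\psi_0\in\Lambda$. If $\psi=\psi_0$ in (2.4), then $(\eta,\psi_0)=\|\psi_0\|^2$. By (2.5) with $j=\psi_0/\tau$ and Markov's inequality, this has probability at most $e^{-\|\psi_0\|^2/2}$. Lemma 2.4 now gives $P(\psi\ne0)\le2q$.

Next fix $o\in H$, and let $j$ be the unit current from $o$ to $x$ in $(H,\tau)$. Since $\tau j$ is a gradient, it is orthogonal to $\psi$, and so $\sum_ej_e\eta_e=u(x)-u(o)$. Also $\sum_e\tau_ej_e^2\le\kappa$. Hence (2.5) gives
$$P(|u(x)-u(o)|>t/2)\le2e^{-t^2/8\kappa}.$$
When $\psi=0$, we have $\theta_x-\theta_o\equiv u(x)-u(o)$ modulo $2\pi$. A union bound over $x$ proves the theorem for $N=2$.

Now let $N\ge3$, and let $E$ be the event in (a) or (b). Let $E'$ be the event that $|\sigma_z|\ge\frac12$ for all $z\in H$, and that $|e^{i\theta_x}-e^{i\theta_y}|>t/2$ for some $x,y\in H$. Conditioning on the last $N-2$ coordinates and using the case $N=2$, we get
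$$P(E')\le Cme^{-c\beta t^2/\rho(H)}.$$

Take $S\in E$, and choose $x,y\in H$ with $|S_x-S_y|>t$. Let $e_1,e_2$ be an orthonormal basis of a plane containing $S_x$ and $S_y$. Consider the matrices $O\in O(N)$ which send $e_1,e_2$ to within $\frac1{100}$ of the first two coordinate vectors. They form a set of Haar measure $c_N>0$, and $c_N$ does not depend on $e_1,e_2$.

On this plane, $O$ followed by the projection is within $\frac1{50}$ of an isometry. It keeps unit vectors at length at least $0.98$, and it shrinks angles by a factor of at most $2$. In case (b), every other spin of $H$ is within $\frac14$ of $S_x$. So in both cases $OS\in E'$. Since $OS$ has the same law as $S$, we conclude that $c_NP(E)\le P(E')$. ∎

*Proof of Theorem 1.2.* By (2.3), it suffices to bound the average correlation of a Villain model on $\Gamma$ with independent resistances of law $\nu_\beta$. Keep a graph $H$ if all its resistances are at most $4/\beta$, and delete it otherwise. These decisions are independent. By Lemma 2.3, each graph is kept with probability at least $\frac34$ when $C_K$ is large.

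Let $H$ be a kept graph, replacing the edge $\{x,x'\}$. Sum over the integer flows in $H$ that carry a given flux $k$ from $x$ to $x'$. Up to a constant factor, this gives the edge of $\Gamma_0$ the weight
$$W(k)=\langle\cos k(\theta_x-\theta_{x'})\rangle_{H,\tau}^{\rm Vil}.$$
For the Villain model on $H$ alone, the two terms in (2.4) are independent. The function $u$ is a Gaussian free field, and $\psi$ has law proportional to $e^{-\|\psi\|^2/2}$. By Lemma 2.4 with $\tau_*=4/\beta$,
$$W(k)=e^{-\bar\tau k^2/2}h(k),\qquad0<\bar\tau\le4\rho/\beta,\qquad1-2q\le h(k)\le1,$$
where $\bar\tau$ is the effective resistance between $x$ and $x'$ in $(H,\tau)$. By taking $C_K$ large we make $\bar\tau\le1/2K$, and we make $q$ as small as we wish, uniformly in $m$ and $\rho$.

We apply Lemma 2.2 with $V(k)=e^{-k^2/2K}$. By (2.1), it is enough to show that for $s=0,1$ the matrix
$$e^{-\lambda(i-j)^2}h(i+j+s),\qquad i,j\in\mathbb Z,\qquad\lambda=\tfrac12\big(\tfrac1K-\bar\tau\big)\in\big[\tfrac1{4K},\tfrac1{2K}\big],$$
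is positive semidefinite.

For $h=1$ this is a convolution operator on $\ell^2(\mathbb Z)$ with symbol $v_{2\lambda}$. The symbol is bounded below by a positive constant depending only on $K$. Restoring $h$ changes the operator by at most $2q\sum_ie^{-\lambda i^2}$ in norm, by the Schur test. So the matrix is positive semidefinite when $q$ is small enough in terms of $K$.

We have now bounded the correlation below by that of the Villain model on the kept edges of $\Gamma_0$. By monotonicity, we may lower the probability of keeping an edge to exactly $\frac34$. ∎

## 3 The dilute model: Proof of Theorems 1.3 and 1.4

### 3.1 Three propositions

Events indexed by $n$ hold *with overwhelming probability* (w.o.p.) if their complements have probability $O(n^{-a})$ for every $a$. For $p>\frac12$, let $L=L(p)$ be Kesten's characteristic length. In statements about $p\downarrow\frac12$, the index is $L$.

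Besides the Russo–Seymour–Welsh (RSW), Harris and BK inequalities, we use the following results.

**(P1)** For each $\delta>0$, under the law of the incipient infinite cluster, $R_{1/2}(0,\partial B(r))\in[r^{\zeta-\delta},r^{\zeta+\delta}]$ w.o.p. as $r\to\infty$ [DMMY26, Corollary 1.3].

**(P2)** The critical one-arm and alternating four-arm probabilities to distance $r$ satisfy $\pi(r)=r^{-5/48+o(1)}$ and $\alpha_4(r)=r^{-5/4+o(1)}$ [LSW02, SW01].

**(P3)** We have $(p-\frac12)L^2\alpha_4(L)\asymp1$, and so $L=(p-\frac12)^{-4/3+o(1)}$. If $n/L\to\infty$, then a rectangle with sides comparable to $n$ has $p$-open crossings in both directions with probability tending to one [Kes87, Nol08].

**(P4)** Call a site $v$ *$r$-important* if there are four disjoint paths in $B(v,r)\setminus\{v\}$, from neighbours of $v$ to $\partial B(v,r)$, which are alternately $p$-open and $\frac12$-closed. For $r\le L$, this has probability at most $C\alpha_4(r)$ [GPS18a, Lemma 8.4]; see also [GPS18b, Section 1.3].

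**(P5)** There is $K<\infty$ for which the Villain model at inverse temperature $K$, on bond percolation of density $\frac23$ on the square lattice, satisfies $\mathbb E\langle\cos(\theta_0-\theta_v)\rangle\ge c/|v|$ for $v\neq0$ [DEG26, Theorem 1.2 and the remark following it].

We record two consequences. First, by RSW and BK,
$$\mathbb P\big(\text{there are }k\text{ disjoint open paths from }B(r)\text{ to }\partial B(2r)\big)\le e^{-ck}.\tag{3.1}$$
Second, for all $\delta,a>0$,
$$\mathbb P\big(0\leftrightarrow\partial B(r),\ R_{1/2}(0,\partial B(r))\notin[r^{\zeta-\delta},r^{\zeta+\delta}]\big)\le Cr^{-a}.\tag{3.2}$$

To prove (3.2), call this event $E$. Condition on a configuration in $B(r)$ for which $E$ holds, and choose $y\in\partial B(r)$ connected to $0$. Outside $B(r)$, ask for an open path from a neighbour of $y$ to $\partial B(4r)$, an open circuit in $B(4r)\setminus B(2r)$, and an open path from $\partial B(2r)$ to $\partial B(m)$. By RSW and Harris,
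$$\mathbb P(E,\,0\leftrightarrow\partial B(m))\ge cr^{-C}\,\mathbb P(E)\,\pi(m).$$
Divide by $\pi(m)$, let $m\to\infty$, and apply (P1).

The first proposition supplies the subgraphs to which we apply Theorem 1.1.

**Proposition 3.1.** *For each $\delta>0$ the following holds w.o.p. Every connected open set $A\subset B(n)$ of diameter at most $s$, where $1\le s\le2n$, lies in a connected subgraph $H$ of $\omega_{1/2}$ such that $H$ is within distance $s$ of $A$ and $\rho(H)\le n^\delta s^\zeta$.*

The other two concern $p\downarrow\frac12$. The second says that the extra sites do not reduce resistances much below scale $L$. The third says that they join the critical clusters into a supercritical network just above that scale.

**Proposition 3.2.** *For each $\delta>0$, $R_p(0,\partial B(L))\ge L^{\zeta-\delta}$ w.o.p.*

**Proposition 3.3.** *Let $n=\lceil L\log L\rceil$. There are random sites $x_u\in B(10nu,2n)$, $u\in\mathbb Z^2$, each determined by the labels in $B(10nu,3n)$, with the following property. Let $\delta>0$, and let $v-u$ be $(1,0)$ or $(0,1)$. With probability tending to one, uniformly in $u$, the graph $\omega_p\cap B(10nu,36n)$ has a connected subgraph $H_{uv}$ which contains $x_u$ and $x_v$ and satisfies $\rho(H_{uv})\le L^{\zeta+\delta}$.*

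### 3.2 Spins on critical clusters

*Proof of Theorem 1.3.* Write $g=g_{1/2,\beta}$, and fix $0<\delta<1/\zeta$.

*Upper bound.* By (P2),
$$g(x)\le\mathbb P(0\leftrightarrow x)\le\pi(\lfloor|x|/3\rfloor)^2=|x|^{-5/24+o(1)}.$$
So the sites with $|x|\le\beta^{1/\zeta+\delta}$ contribute at most $\beta^{(43/24+k)(1/\zeta+\delta)+o(1)}$ to the sum.

For the remaining sites, $\beta\le|x|^{\zeta-2\varepsilon}$ for some $\varepsilon=\varepsilon(\delta)>0$. Lemma 2.1 and (3.2) then give $g(x)\le Ce^{-|x|^\varepsilon/4}+C_a|x|^{-a}$ for every $a$. Their total contribution is bounded.

*Lower bound.* Let $n$ be the largest power of two not exceeding $\beta^{1/\zeta-\delta}$. Choose $\varepsilon=\varepsilon(\delta)>0$ with $\beta\ge n^{\zeta+6\varepsilon}$, and put $t=n^{-2\varepsilon}$. Let $\mathcal C(x,s)$ be the open cluster of $x$ within $B(x,s)$.

By Proposition 3.1 and (3.1), the following hold w.o.p.

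1. For each open $x\in B(6n)$ and each power of two $s\le n$, there is a connected open subgraph $H(x,s)$ with $\mathcal C(x,s)\subset H(x,s)\subset B(x,3s)$ and $\rho(H(x,s))\le Cn^{\zeta+\varepsilon}$.
2. For $z\in B(10n)$ and $1\le r\le n$, at most $n^\varepsilon$ disjoint open paths join $B(z,r)$ to $\partial B(z,2r)$.

Fix such an environment. By Theorem 1.1 and a union bound, with $P$-probability $1-o(1)$ every open edge in $B(10n)$ has oscillation at most $t/81$, and no $H(x,s)$ has oscillation in $(t,\frac14]$. We claim that on this event
$$\operatorname{osc}(\mathcal C(x,s))\le t\quad\text{for all powers of two }s\le n\text{ and all open }x\in B(6(n-s)).\tag{3.3}$$

For $s\le4$ this follows from the bound on edges. Let $s\ge8$, and assume (3.3) for $s/2$. Put $H=H(x,s)$ and $r=s/8$. Note that $H\subset B(6(n-s/2))$.

The graph $H$ meets at most $C$ of the boxes $B(z,r)$ with $z\in r\mathbb Z^2$. For each such $z$, the set $H\cap B(z,r)$ meets at most $n^\varepsilon$ open clusters of $B(z,2r)$. Indeed, either $H\subset B(z,2r)$, or all of these clusters reach $\partial B(z,2r)$. Each of them lies in $\mathcal C(x',s/2)$ for some $x'\in H$.

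So $H$ is covered by $Cn^\varepsilon$ sets of oscillation at most $t$. Since $H$ is connected, $\operatorname{osc}(H)\le Cn^\varepsilon t\le\frac14$. Values in $(t,\frac14]$ have been excluded, and hence $\operatorname{osc}(H)\le t$. This proves (3.3).

Taking $s=n$, we find that w.o.p. $\langle S_0\cdot S_x\rangle\ge\frac12$ for every $x\in\mathcal C(0,n)$. By RSW and Harris, $\mathbb P(x\in\mathcal C(0,n))\ge c\pi(n)^2$ for $|x|\le n/2$. Since correlations are nonnegative,
$$\sum_x|x|^kg(x)\ge cn^{k+2}\pi(n)^2=n^{43/24+k+o(1)}.$$
Letting $\delta\to0$ in both bounds completes the proof. ∎

### 3.3 The BKT temperature

By (P3), $(p-\frac12)^{-\phi\pm\delta}=L^{\zeta\mp3\delta/4+o(1)}$. We may assume that $\delta$ is small. By monotonicity in $\beta$, it then suffices to prove (a) for $\beta=L^{\zeta-\delta/2}$, and (b) for $\beta=L^{\zeta+\delta/2}$. Write $g=g_{p,\beta}$.

*Proof of Theorem 1.4(a).* Let $|x|>L+1$. Let $\Gamma_2$ consist of the edges of $\omega_p$ with an endpoint in $B(x,L)$, and let $\Gamma_1$ consist of the other edges. Their common vertices lie in $D=\partial B(x,L+1)$. By the Lieb–Rivasseau inequality and Lemma 2.1, applied in finite boxes,
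$$\langle S_0\cdot S_x\rangle\le Y\sum_{z\in D}\langle S_0\cdot S_z\rangle_{\Gamma_1},\qquad Y=\exp\big(-R_p(x,\partial B(x,L))/4\beta\big).$$

The variable $Y$ depends only on the labels in $B(x,L)$, so it is independent of $\Gamma_1$. Taking expectations and using Ginibre's inequality,
$$g(x)\le8(L+1)\,\mathbb EY\,\max_{z\in D}g(z).$$
By Proposition 3.2, $\mathbb EY\le\exp(-L^{\delta/4}/4)+O(L^{-2})$. For large $L$ the prefactor is therefore at most $\frac12$, and iteration gives exponential decay. ∎

*Proof of Theorem 1.4(b).* We use a block construction of the kind found in [DG25], with the graphs $H_{uv}$ in the role of edges.

Apply Proposition 3.3 with $\delta/4$ in place of $\delta$. Call the bond $uv$ of the square lattice *good* if $H_{uv}$ exists. The good bonds form a process with a fixed finite range of dependence, and their density tends to one. By [LSS97], for $p$ close to $\frac12$ they dominate independent bond percolation of density $\frac89$.

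Given a site $y$, choose $v$ with $y\in B(10nv,5n)$. Let $\omega^+$ be obtained from $\omega_p$ by opening every site of $B(5n)\cup B(10nv,5n)$. Then
$$g(y)\ge p^{2(10n+1)^2}\,\mathbb E\langle S_0\cdot S_y\rangle_{\omega^+}.$$

Let $\tilde\Gamma$ consist of disjoint copies of the graphs $H_{uu'}$, one for each good bond, glued together only at the points $x_u$. Attach to $\tilde\Gamma$ copies of two lattice paths in $\omega^+$, from $x_0$ to $0$ and from $x_v$ to $y$, each of length at most $14n$. No lattice edge is copied more than $130$ times.

Give every copied edge the coupling $\beta/130$. Identifying all the copies of each site produces a subgraph of $\omega^+$ with couplings at most $\beta$. Each edge of an attached path multiplies the correlation by a fixed positive number. So Ginibre's inequality gives
$$\langle S_0\cdot S_y\rangle_{\omega^+}\ge c(p)\,\langle S_{x_0}\cdot S_{x_v}\rangle_{\tilde\Gamma}.$$

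Let $K$ be as in (P5). Each block has at most $m=Cn^2$ edges, and for large $L$,
$$\beta/130\ge C_KL^{\zeta+\delta/4}\log(2m).$$
Apply Theorem 1.2 to finite parts of $\tilde\Gamma$ and pass to the limit. Since $\frac89\cdot\frac34=\frac23$, the average of $\langle S_{x_0}\cdot S_{x_v}\rangle_{\tilde\Gamma}$ is at least the average Villain correlation in (P5). Hence $g(y)\ge c(p)/(1+|y|)$. ∎

## 4 Critical resistance estimates: Proof of Proposition 3.1

Estimates of this type are proved in much sharper forms in [DMMY26]. We give a short derivation of the versions we need from the one-point bound (3.2).

Fix $\delta>0$. Let $\mathcal G(n,\delta)$ be the event that the following hold for all $x\in B(10n)$ and $1\le r\le10n$.

**(G1)** If $x\leftrightarrow\partial B(x,r)$, then $n^{-\delta}r^\zeta\le R_{1/2}(x,\partial B(x,r))\le n^\delta r^\zeta$.

**(G2)** At most $n^\delta$ disjoint open paths join $B(x,r)$ to $\partial B(x,2r)$.

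This event holds w.o.p. Indeed, (G2) follows from (3.1), and (G1) follows from (3.2) when $r\ge n^{\delta/3}$. For smaller $r$, the resistance in (G1) lies between $\frac16$ and $(2r+1)^2$.

We use the path decomposition of a unit current $i$ [LP16, Section 3.1]. This is a random self-avoiding path from the source to the sink which uses each edge $e$ with probability $|i(e)|$.

The next lemma turns one-point bounds into bounds between two points. The idea is that well-separated values of a function of small energy force disjoint crossings.

**Lemma 4.1.** *Assume $\mathcal G(n,\delta)$, and let $1\le r\le n$. Let $\gamma\subset B(5n)$ be an open path from $x$ to $x'$ with diameter at least $6r$. For $z\in r\mathbb Z^2$, let $\Gamma_z$ be the union of the open clusters of $B(z,2r)$ that meet $\gamma\cap B(z,r)$. Then for every function $f$,*
$$|f(x)-f(x')|\le Cn^{3\delta/2}r^{\zeta/2}\sum_z\mathcal E(f;\Gamma_z)^{1/2}.$$

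*Proof.* Fix $z$, and put $w=\big(n^\delta(3r)^\zeta\,\mathcal E(f;\Gamma_z)\big)^{1/2}$. Let $y\in\gamma\cap B(z,r)$. Then $y\leftrightarrow\partial B(y,3r)$, and every path making this connection meets $\partial B(z,2r)$. By (G1), the unit current from $y$ to $\partial B(z,2r)$ has energy at most $n^\delta(3r)^\zeta$. It is supported in $\Gamma_z$.

By Cauchy–Schwarz, the expected total variation of $f$ along the associated random path is at most $w$. Hence there is an open path from $y$ to $\partial B(z,2r)$ on which $|f-f(y)|\le w$.

Points $y$ whose values differ by more than $2w$ give disjoint paths. By (G2), the set $f(\gamma\cap B(z,r))$ is therefore covered by at most $n^\delta$ intervals of length $4w$.

To each edge of $\gamma$ associate the interval between the values of $f$ at its ends. An edge of $\gamma$ with an endpoint in $B(z,r)$ lies in $\Gamma_z$, so its interval has length at most $w$. The union of the intervals of these edges thus has measure at most $6n^\delta w$. As $z$ varies, these unions cover the interval between $f(x)$ and $f(x')$. ∎

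For a set $A$ of open sites, let $A^{[s]}$ be the graph induced by the sites of all open paths that start in $A$ and have diameter at most $s$.

Let $\gamma\subset B(5n)$ be an open path from $x$ to $x'$, with diameter $d\le2n$. On $\mathcal G(n,\delta)$ we have
$$R_{\gamma^{[d/2]}}(x,x')\le Cn^{3\delta}d^\zeta.\tag{4.1}$$
This is trivial for $d<8$. Otherwise apply Lemma 4.1 with $r=\lfloor d/8\rfloor$. At most $C$ of the graphs $\Gamma_z$ are nonempty, and each lies in $\gamma^{[d/2]}$. So (4.1) follows from Dirichlet's principle.

*Proof of Proposition 3.1.* Work on $\mathcal G(n,\delta/4)$. Set $A_0=A$ and $A_j=A_{j-1}^{[2^{-j}s]}$. The sequence is constant after $O(\log n)$ steps, and we let $H$ be its last member. This graph is connected and lies within distance $s$ of $A$.

Put $D=Cn^{3\delta/4}s^\zeta$. By (4.1), any two points of $A_0$ are within resistance $D$ of each other in $A_1$. Each point of $A_j$ is joined to $A_{j-1}$ by a path in $A_j$ of diameter at most $2^{-j}s$. By (4.1) again, it is within resistance $D$ of a point of $A_{j-1}$ in the graph $A_{j+1}$.

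Rayleigh monotonicity and the triangle inequality now give $\rho(H)\le CD\log n\le n^\delta s^\zeta$ for large $n$. ∎

In Section 5 we also need a lower bound for annuli.

**Lemma 4.2.** *For each $\delta>0$, w.o.p. $R_{1/2}(B(s),\partial B(2s))\ge n^{-\delta}s^\zeta$ for all $1\le s\le n$.*

*Proof.* It suffices to prove the bound $n^{-C\delta}s^\zeta$ on $\mathcal G(n,\delta)$, for large $n$. Let $r=\lfloor sn^{-5\delta/\zeta}\rfloor$. If $r=0$, the trivial lower bound $c/s$ is enough. So assume $r\ge1$.

Consider the pairs $(z,\mathcal C)$ in which $z\in r\mathbb Z^2\cap B(s+r)$, and $\mathcal C$ is an open cluster of $B(z,2r)$ that meets $B(z,r)$ and is connected to $\partial B(2s)$. By (G2), there are at most $Cn^\delta(s/r)^2\le n^{C\delta}$ such pairs.

For each pair choose $y\in\mathcal C$. By (G1), there is a function $f_y\ge0$ with $f_y(y)=1$, supported in $B(y,\lfloor s/2\rfloor)$, whose energy is at most $Cn^\delta s^{-\zeta}$. By (4.1), on $\mathcal C$ we have
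$$|1-f_y|^2\le Cn^{3\delta}r^\zeta\cdot n^\delta s^{-\zeta}\le Cn^{-\delta}\le\tfrac14.$$

Let $f=1\wedge2\max_yf_y$, and reset $f$ to $1$ on the clusters that do not meet $\partial B(2s)$. Then $f=1$ on the open sites of $B(s)$, and $f=0$ on those of $\partial B(2s)$. The energy of a maximum is at most the sum of the energies, so $f$ has energy at most $n^{C\delta}s^{-\zeta}$. ∎

## 5 Near-critical resistance estimates: Proof of Propositions 3.2 and 3.3

Call a site $v$ *sprinkled* if $\frac12<U_v\le p$. Whether $v$ is $r$-important does not depend on $U_v$. So (P2)–(P4) give, uniformly in $1\le r\le L$,
$$\mathbb P(v\text{ is sprinkled and }r\text{-important})\le L^{-3/4+o(1)}r^{-5/4}.\tag{5.1}$$

### 5.1 A rerouting lemma

As in [GPS18a], sprinkled sites which are not important can be ignored.

**Lemma 5.1.** *Let $\gamma$ be a $p$-open path from $x$ to $y$, and let $r\ge1$. There is a path $\gamma'$ from $x$ to $y$, within distance $r$ of $\gamma$, such that each site of $\gamma'$ outside $B(x,r)\cup B(y,r)$ is either open or an $r$-important sprinkled site of $\gamma$.*

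*Proof.* Start with the set consisting of $\gamma$ and all open sites within distance $r$ of $\gamma$. One at a time, delete the sprinkled sites of $\gamma$ which lie outside $B(x,r)\cup B(y,r)$ and are not $r$-important. We check that $x$ and $y$ remain connected.

Suppose that $v$ is about to be deleted, and that it lies on a self-avoiding path from $x$ to $y$ in the current set. This path contains two disjoint $p$-open arms from neighbours of $v$ to $\partial B(v,r)$.

Suppose these arms are not connected by the current set within $B(v,r)\setminus\{v\}$. By planar duality, they are then separated by two arms in the complement of the current set. The current set contains every open site of $B(v,r)$, so these two arms are $\frac12$-closed. This would make $v$ an $r$-important site. Hence the original arms are connected, and the path can be diverted around $v$. ∎

### 5.2 The lower bound

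*Proof of Proposition 3.2.* Let $X(z,r)=R_p(B(z,r),\partial B(z,5r))$. Fix an integer $M\ge2$, and put
$$k=\lceil\log L\rceil^2,\qquad\ell=\lceil L^{1/(4M)}\rceil,\qquad r_j=(k\ell)^j\quad(0\le j\le4M-4).$$
We show by induction on $j$ that
$$\text{for every }\delta>0,\qquad X(0,2r_j)\ge L^{-\delta}r_j^\zeta\quad\text{w.o.p.}\tag{5.2}$$

This is enough. At the last value of $j$ we have $r_j=L^{1-1/M+o(1)}$ and $R_p(0,\partial B(L))\ge X(0,2r_j)$, and $M$ is arbitrary.

For $j=0$, (5.2) is trivial. Assume it for some $j<4M-4$, and write $r=r_j$ and $s=\ell r$. We first obtain a bound at scale $s$, and then improve its probability.

*Step 1: comparison with the critical network.* Since $r\le L^{1-1/M}$, (5.1) shows that the expected number of $r$-important sprinkled sites in $B(5s)$ is at most
$$\ell^2(r/L)^{3/4}L^{o(1)}\le L^{-1/(4M)+o(1)}.$$
So with probability at least $1-L^{-1/(5M)}$, all of the following hold.

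1. There is no $r$-important sprinkled site in $B(5s)$.
2. $X(z,2r)\ge L^{-\delta}r^\zeta$ for all $z\in B(5s)$.
3. The event $\mathcal G(L,\delta)$ occurs.
4. There is a function $f$ on $\omega_{1/2}$, equal to $1$ on $B(2s)$ and to $0$ on $\partial B(4s)$, with energy at most $L^\delta s^{-\zeta}$.

Here the second statement uses the induction hypothesis, and the fourth uses Lemma 4.2.

Suppose that $X(0,s)<\infty$. Let $i$ be the unit current in $\omega_p$ from $B(s)$ to $\partial B(5s)$, and let $\gamma$ be its random path. By Lemma 5.1, there is an open path from $B(2s)$ to $\partial B(4s)$ which lies within distance $r$ of $\gamma$.

Apply Lemma 4.1 to this open path and the function $f$, and then average over $\gamma$. This gives
$$1\le CL^{3\delta/2}r^{\zeta/2}\sum_{z\in r\mathbb Z^2\cap B(5s)}m_z\,\mathcal E(f;B(z,2r))^{1/2},\tag{5.3}$$
where $m_z$ is the probability that $\gamma$ meets $B(z,2r)$.

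If $\gamma$ meets $B(z,2r)$, then it contains a crossing between $B(z,2r)$ and $\partial B(z,10r)$. Orient this crossing outwards and average it, conditionally on $\gamma$ meeting $B(z,2r)$. The result is a unit flow across the annulus which is bounded by $|i|/m_z$. By Thomson's principle,
$$m_z^2\,L^{-\delta}r^\zeta\le m_z^2\,X(z,2r)\le\sum_{e\subset B(z,10r)}i(e)^2.$$

Insert this in (5.3). The boxes $B(z,10r)$ have bounded overlap, so Cauchy–Schwarz gives
$$1\le CL^{2\delta}\,\big(L^\delta s^{-\zeta}\big)^{1/2}X(0,s)^{1/2}.$$
Therefore, for large $L$,
$$\mathbb P\big(X(0,s)\ge L^{-6\delta}s^\zeta\big)\ge1-L^{-1/(5M)}.\tag{5.4}$$

*Step 2: improving the probability.* Consider the rings $\partial B(as)$, where $a$ is a multiple of $11$ in $[3k,9k]$. There are at least $k/2$ of them. Each is covered by at most $72k$ boxes $B(z,s)$, with $z\in s\mathbb Z^2$ on the ring.

Call a ring *resistive* if $X(z,s)\ge L^{-6\delta}s^\zeta$ for all these $z$. By (5.4), each ring is resistive with probability at least $\frac12$. Different rings depend on disjoint sets of labels. So, except with probability $2^{-k/2}$, some ring is resistive.

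On a resistive ring, take the maximum of the potentials that define the resistances $X(z,s)$, and reset it to $1$ inside the ring. This function equals $1$ on $B(2ks)$ and $0$ on $\partial B(10ks)$. Its energy is at most $72kL^{6\delta}s^{-\zeta}$. Since $ks=r_{j+1}$, we obtain $X(0,2r_{j+1})\ge L^{-7\delta}r_{j+1}^\zeta$ w.o.p. As $\delta$ is arbitrary, this advances the induction. ∎

### 5.3 Construction of the blocks

*Proof of Proposition 3.3.* Let $\omega^*$ consist of the open sites together with the $L$-important sprinkled sites. Then $\omega^*\subset\omega_p$, and membership of a site in $\omega^*$ is determined by the labels within distance $L$ of it.

Take a rectangle with sides between $n/2$ and $20n$. Lengthen it by $2L$ at both ends, and narrow it by $2L$ on both sides. By (P3), the new rectangle has a $p$-open crossing with probability tending to one. Lemma 5.1, with $r=L$, turns this into a crossing of the original rectangle in $\omega^*$.

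Let $x_u$ be the first site, in lexicographic order, that lies on an $\omega^*$-circuit surrounding $B(10nu,n)$ in $B(10nu,2n)\setminus B(10nu,n)$. If there is no such circuit, let $x_u=10nu$.

By translation we may take $u=0$. With probability tending to one, circuits exist for both $0$ and $v$, and an $\omega^*$-path in $B(12n)$ joins $B(n)$ to $B(10nv,n)$. This path meets both circuits. Hence $x_0$ and $x_v$ are joined by a self-avoiding $\omega^*$-path $\gamma\subset B(12n)$.

By (5.1), the expected number of sprinkled sites of $\omega^*$ in $B(12n)$ is at most $n^2L^{-2+o(1)}=L^{o(1)}$. So with probability tending to one there are at most $L^{\delta/2}$ of them. They cut $\gamma$ into at most $L^{\delta/2}+1$ open segments.

By Proposition 3.1, w.o.p. each segment lies in a connected open subgraph $H$ of $B(36n)$ with $\rho(H)\le L^{\zeta+\delta/3}$. Let $H_{0v}$ be the union of $\gamma$ and these subgraphs. Rayleigh monotonicity and the triangle inequality give
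$$\rho(H_{0v})\le(L^{\delta/2}+1)L^{\zeta+\delta/3}+2L^{\delta/2}\le L^{\zeta+\delta}$$
for large $L$. ∎
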